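\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{pty}{Property}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\con}{contr}
\DeclareMathOperator{\im}{im}
\newcommand{\HH}{\mathrm{HH}}

\begin{document}
\title{Mirror Symmetry for Every FJRW-Ring}
\author{Claude}
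\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $W$ be any non-degenerate quasi-homogeneous polynomial, invertible or not, and let $G$ be any admissible group of diagonal symmetries. Transposing the rectangular exponent matrix of $W$ gives a polynomial $W^T$ and a dual group $G^T$, which may have positive dimension. We prove that the FJRW-ring of $(W,G)$, in its algebraic construction by Polishchuk and Vaintrob, is isomorphic as a graded Frobenius algebra to the Hochschild cohomology of matrix factorizations of $W^T$ on any generic GIT quotient by $G^T$. We also give one closed formula for all three-point correlators, with arbitrary broad insertions.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

In this paper we prove Landau-Ginzburg mirror symmetry, at the level of Frobenius algebras, for every non-degenerate quasi-homogeneous polynomial $W$ and every admissible group $G$. The polynomial need not be invertible and the group need not be maximal. In the course of the proof we compute the FJRW-ring of every such pair.

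The A-model is due to Fan, Jarvis and Ruan \cite{FJR}. Krawitz, Priddis, Acosta, Bergin and Rathnakumara \cite{KPABR} computed it for the unimodal and bimodal singularities. In the invertible cases with maximal group, they found the Milnor ring of the Berglund-H\"ubsch transpose \cite{BH}. For invertible polynomials with maximal group the correspondence is now known in all genera \cite{Kr,HLSW,HPSV}. For smaller groups, Krawitz \cite{Kr} matched the state spaces, and Francis, Jarvis, Johnson and Suggs \cite{FJJS} matched the rings for a restricted class of invertible pairs. Recent papers match the Frobenius manifolds for ADE singularities \cite{Ba} and for $x^p+y^q$ \cite{HeL}. As is pointed out in \cite{HPSV}, even the three-point correlators have not been known in general.

For non-invertible polynomials, the examples $J_{3,0}$ and $W_{1,0}$ of \cite{KPABR} indicate that the mirror cannot always be a Milnor ring; see also \cite{Co}. The mirror used here is the toric Landau-Ginzburg model proposed by Clarke \cite{Cl}. Harder and Lee \cite{HaL} proved a duality of Hodge numbers for a class of Clarke's pairs, and Borisov \cite{Bo} proposed a related duality of vertex algebras. Neither compares products with FJRW theory, which is our subject.

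Throughout, FJRW theory means the algebraic theory of Polishchuk and Vaintrob \cite{PV}, as in \cite{HPSV,HeL}. It is expected to agree with the analytic theory of \cite{FJR}; we neither use nor prove this. We make no claim about correlators with four or more points.

\subsection{Outline of Paper}
\begin{itemize}
\item Section \ref{intro}: Introduction
 \begin{itemize}
 \item \ref{constr} The two rings and the mirror theorem
 \item \ref{notation} Flats and the correlator formula
 \item \ref{ex} A non-invertible example
 \item \ref{form} Four properties shared by the two models
 \end{itemize}
\item Section \ref{comp}: Computations
 \begin{itemize}
 \item \ref{flats} Flats
 \item \ref{amodel} The A-model
 \item \ref{weights} Weights in the B-model
 \item \ref{bmodel} Products in the B-model
 \item \ref{states} Comparison of the state spaces
 \item \ref{iso} The mirror isomorphism
 \end{itemize}
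\end{itemize}

\subsection{Review of Construction}\label{constr}

Write $W=\sum_{m\in\Delta}c_mx^m$, with $\Delta\subset\NN^N$ and all $c_m\neq0$. We assume that the equations $\br{q,m}=1$ for $m\in\Delta$ have a unique solution $q$, that $0<q_j<1$, and that the origin is the only critical point of $W$. A group $G$ of diagonal symmetries of $W$ is \emph{admissible} if it contains $J=e^{2\pi iq}$. We write each $g\in G$ as $e^{2\pi i\Theta^g}$ with $\Theta^g\in[0,1)^N$, and put $\Fix g=\{j:\Theta^g_j=0\}$. The sum of the coordinates of a vector $n$ is denoted by $|n|$.

For $I\subset[N]=\{1,\dots,N\}$, let $\Delta_I$ be the set of points of $\Delta$ supported in $I$, and let $W_I=W|_{\C^I}$. We call $I$ \emph{good} if the origin is the only critical point of $W_I$. The fixed coordinates of any subgroup of $G$ form a good set. For good $I$ put
\[
\sA_I=\Omega^{|I|}(\C^I)\big/dW_I\wedge\Omega^{|I|-1}(\C^I),\qquad \sA_\emptyset=\C .
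\]
This is the Hochschild homology of the category of matrix factorizations of $W_I$. It has parity $|I|$, and $G$ acts on it by push-forward. Let $\zeta=e^{\pi iq}$. The functor $(\mathcal E,\mathcal E')\mapsto\Gamma(\zeta_*\mathcal E\otimes\mathcal E')$ induces a non-degenerate pairing $\eta_I$ on $\sA_I$. In each weighted degree it is a root of unity times the residue pairing \cite{PV0,PV}.

The state space and its grading are
\[
\sH_{W,G}=\bigoplus_{g\in G}(\sA_{\Fix g})^G,\qquad \deg_W=|\Fix g|+2|\Theta^g-q|\quad\text{on the sector }g .
\]
If $\Fix g=\emptyset$, the sector is \emph{narrow} and has a canonical generator $e_g$. Otherwise it is \emph{broad}. The unit is $e_J$, and $e_{J^{-1}}$ has degree $2\hat c$, where $\hat c=\sum(1-2q_j)$. The product is defined by the genus-zero three-point correlators, whose construction we recall in Section \ref{amodel}. It is supercommutative.

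We turn to the mirror. Let $\Lambda=\{n\in\Q^N:e^{2\pi in}\in G\}$. Introduce a variable $z_m$ for each $m\in\Delta$, and put $y^n=\prod_mz_m^{\br{n,m}}$ for $n\in\Lambda$. We write $\varepsilon_j$ for the $j$-th basis vector and $y_j=y^{\varepsilon_j}$. Define
\[
W^T=y_1+\dots+y_N=\sum_{j=1}^N\prod_{m\in\Delta}z_m^{m_j},\qquad
G^T=\{z\in(\C^*)^\Delta: y^n(z)=1\text{ for all }n\in\Lambda\}.
\]
The GIT quotients of $\C^\Delta$ by $G^T$ for generic characters correspond to the regular triangulations $\Sigma$ of $\Delta$, where a triangulation need not use every point. Explicitly,
\[
Y=[U_\Sigma/G^T],\qquad U_\Sigma=\{z:\ \{m:z_m=0\}\text{ is a simplex of }\Sigma\}.
\]
This is a smooth toric Calabi-Yau orbifold of dimension $N$.

The B-model is the Hochschild cohomology $\HH^*(Y,W^T)$ of the $\Z/2$-graded category of matrix factorizations. We use its standard description \cite{LP,Pr} as the algebra $\Ext^*(\delta_*\OO,\delta_*\OO)$, where $\delta$ is the diagonal and $\Ext$ is taken among factorizations of $p_1^*W^T-p_2^*W^T$ on $Y\times Y$. Rescaling all the $y_j$ together gives it a $\Q$-grading, in which a regular function $y^n$ has degree $2|n|$. Let $\one=(1,\dots,1)$.

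\begin{thm}\label{main}
For every $W$, every admissible $G$ and every $\Sigma$, there is an isomorphism of graded supercommutative Frobenius algebras
\[
\sH_{W,G}\;\cong\;\HH^*(Y,W^T)
\]
which sends $e_g$ to $y^{\Theta^g-q}$ for each narrow $g$. The trace on the right is the coefficient of $y^{\one-2q}$.
\end{thm}

\begin{remark}
If $W$ is invertible, then $G^T$ is the dual group of \cite{BHe,Kr} and $Y=[\C^N/G^T]$. In that case the right side is the orbifold Jacobian algebra \cite{Sh,BT}. In general the critical locus of $W^T$ is compact but need not be finite. On the broad sectors our isomorphism depends on choices.
\end{remark}

\subsection{Additional Notation}\label{notation}

We write $\one_S$ for the indicator vector of a set $S$. A \emph{flat} of a good set $I$ is a partition $f=(I',A,B)$ of $I$ such that every monomial of $W_I$ which involves a variable of $A$ also involves a variable of $B$. Equivalently,
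\[
W_I=W_{I'}+\sum_{b\in B}x_bw_b
\]
for some quasi-homogeneous polynomials $w_b$. The flat is \emph{tight} if $|A|=|B|$, and \emph{trivial} if $I'=I$. Let $i:\C^{I'\cup A}\to\C^I$ be the inclusion and $p:\C^{I'\cup A}\to\C^{I'}$ the projection. If $I'$ is good, the functors $i_*p^*$ and $p_*i^*$ induce maps
\[
\lambda_f:\sA_{I'}\to\sA_I,\qquad\rho_f:\sA_I\to\sA_{I'} .
\]
They are adjoint by the projection formula. We will see that for a tight flat
\begin{equation}\label{wedge}
\lambda_f(\beta)=\pm\,\beta\wedge\prod_{b\in B}dx_b\wedge dw_b .
\end{equation}
For any two index sets of the same size, put
\[
c(A,B)=\frac{\prod_{b\in B}(1-q_b)}{\prod_{a\in A}(-q_a)} .
\]

A correlator of sectors $g_1,g_2,g_3$ vanishes unless $g_1g_2g_3=J$. Assume this, write $\Theta^k=\Theta^{g_k}$, and let
\[
l=q-\Theta^1-\Theta^2-\Theta^3\in\{0,-1,-2\}^N
\]
be the vector of line bundle degrees. No variable is fixed by all three $g_k$. We use the following sets of variables.
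\begin{itemize}
\item $I_{12}=\Fix g_1\cap\Fix g_2$, and similarly $I_{13}$ and $I_{23}$. On these $l_j=0$.
\item $A_k$ and $B_k$, for $k=1,2,3$, contain the variables fixed by $g_k$ alone with $l_j=0$ and $l_j=-1$ respectively.
\item $A_0$ and $B_0$ contain the variables fixed by no $g_k$ with $l_j=0$ and $l_j=-2$ respectively.
\end{itemize}
Call the triple \emph{tight} if $|A_k|=|B_k|$ for $k=0,1,2,3$.

By Lemma \ref{triple} below, $f_1=(I_{12}\cup I_{13},A_1,B_1)$ is a flat of $\Fix g_1$, and $\sA_{I_{12}\cup I_{13}}=\sA_{I_{12}}\otimes\sA_{I_{13}}$. Define $f_2$ and $f_3$ in the same way. Each of $\sA_{I_{12}},\sA_{I_{13}},\sA_{I_{23}}$ occurs twice in the target of $\rho_{f_1}\otimes\rho_{f_2}\otimes\rho_{f_3}$. We denote by $\con$ the contraction of these three pairs by $\eta$, with Koszul signs.

\begin{thm}\label{formula}
Let $g_1g_2g_3=J$, and let $a_k$ lie in the sector $g_k$. If the triple is not tight, then $\br{a_1,a_2,a_3}=0$. If it is tight, then
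\begin{equation}\label{corr}
\br{a_1,a_2,a_3}=c(A_0,B_0)\,\con\big(\rho_{f_1}a_1\otimes\rho_{f_2}a_2\otimes\rho_{f_3}a_3\big).
\end{equation}
\end{thm}

\subsection{An example}\label{ex}

Let
\[
W=x_1^{16}+x_1x_2^5+x_1x_3^3+x_2^2x_3^2,\qquad q=\tfrac1{16}(1,3,5),\qquad G=\br J\cong\Z/16\Z .
\]
No invertible polynomial has these weights, so this pair cannot be deformed to an invertible one. There are fifteen narrow classes $e_k=e_{J^k}$, and the broad sector is odd of dimension eight. The transpose is
\[
W^T=z_1^{16}z_2z_3+z_2^5z_4^2+z_3^3z_4^2 ,
\]
and $G^T=\C^*$ acts with weights $(-1,6,10,-15)$. One of the two quotients is the total space of $\OO(-1)\oplus\OO(-15)$ over $\mathbb P(6,10)$. There $W^T$ is critical along the whole zero section.

For three insertions of $e_{11}$ we find $l=(-2,0,-1)$, so $A_0=\{2\}$ and $B_0=\{1\}$. Theorem \ref{formula} gives $e_{11}^3=-5e_{15}$. The mirror map sends $e_{11}$ to $z_1^{10}z_3$ and $e_{15}$ to $z_1^{14}z_2^4z_3^2z_4^2$, and indeed
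\[
(z_1^{10}z_3)^3+5z_1^{14}z_2^4z_3^2z_4^2=z_1^{14}z_3^2\,\partial W^T/\partial z_2 .
\]
The eight odd classes come from twisted sectors of $Y$. The element $-1\in G^T$ fixes the zero section and contributes two. Each primitive sixth or tenth root of unity contributes one.

\begin{remark}
For $J_{3,0}=x_1^3+bx_1^2x_2^3+x_2^9$ and $G=\br J$, we have $W^T=z_1^3z_2^2+z_2^3z_3^9$, and $G^T=\C^*$ has weights $(2,-3,1)$. The quotient with $z_2\ne0$ is $[\C^2/\mu_3]$ with potential $z_1^3+z_3^9$. This supplies the mirror that is missing in \cite{KPABR}.
\end{remark}

\subsection{Format of results}\label{form}

We will describe each of the two rings by the following data.
\begin{itemize}
\item For each good $I$, a finite-dimensional $G$-module $H_I$ of parity $|I|$, with a non-degenerate invariant pairing $\eta_I$. Here $H_\emptyset=\C$.
\item K\"unneth isomorphisms $H_{I\sqcup I'}=H_I\otimes H_{I'}$ whenever $W_{I\sqcup I'}=W_I+W_{I'}$.
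\item Equivariant maps $\lambda_f$ and $\rho_f$ for each tight flat $f$, equal to the identity if $f$ is trivial.
\end{itemize}
On each side we will establish four properties.

\begin{pty}
Symmetry: $\eta_I(a,b)=(-1)^{|I|}\eta_I(J^{-1}b,a)$.
\end{pty}

\begin{pty}
Sums: The K\"unneth isomorphisms are associative and symmetric, and they respect $G$, $\eta$ and $\lambda$.
\end{pty}

\begin{pty}
Intersections: Let $f=(I_1,A,B)$ and $f'=(I_2,A',B')$ be tight flats of $I$. Denote by $f'|I_1$ and $f|I_2$ the induced partitions of $I_1$ and $I_2$. Then
\[
\eta_I(\lambda_f\beta,\lambda_{f'}\beta')=c(A\cap A',B\cap B')\;\eta_{I_1\cap I_2}(\rho_{f'|I_1}\beta,\ \rho_{f|I_2}\beta').
\]
\end{pty}

\begin{pty}
Correlators: The sector $g$ of the ring is $(H_{\Fix g})^G$, in degree $\deg_W$, and the correlators are as in Theorem \ref{formula}.
\end{pty}

Taking one flat trivial in Property 3 shows that $\lambda_f$ and $\rho_f$ are adjoint. Taking $f=f'$ then gives
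\begin{equation}\label{split}
\rho_f\lambda_f=c(A,B),\qquad\text{and hence}\qquad H_I=\im\lambda_f\oplus\ker\rho_f .
\end{equation}
The last step of the proof is to construct an isomorphism between the two sets of data.

\section{Computations}\label{comp}

\subsection{Flats}\label{flats}

Suppose that $A$ supports no point of a subset $\theta\subset\Delta$. We call $b$ a \emph{neighbor} of $A$ in $\theta$ if $\theta$ contains a point $\varepsilon_b+m'$ with $m'$ supported in $A$. Then $b\notin A$, and $m'\ne0$ because $W$ has no linear terms.

\begin{lem}\label{hall}
Let $I$ be good.
\begin{enumerate}
\item[(a)] Suppose $A\subset I$ supports no point of $\Delta$. The derivatives $\partial_bW$, for $b$ a neighbor of $A$ in $\Delta_I$, have no common zero on $\C^A\setminus0$. In particular there are at least $|A|$ neighbors.
\item[(b)] Every flat $(I',A,B)$ of $I$ has $|A|\le|B|$. If it is tight, then $I'$ is good.
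\item[(c)] In Property 3, $f'|I_1$ and $f|I_2$ are tight flats, and $|A\cap A'|=|B\cap B'|$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) All other partial derivatives of $W_I$ vanish identically on $\C^A$.

(b) The neighbors of $A$ lie in $B$, which gives the inequality. The zero set of the $w_b$ in $\mathrm{Crit}(W_{I'})\times\C^A$ is critical for $W_I$, so it is the origin. Hence $\dim\mathrm{Crit}(W_{I'})+|A|\le|B|$.

(c) The induced partitions are flats, and the neighbors of $A\cap A'$ lie in $B\cap B'$. Thus
\[
|A\cap I_2|\le|B\cap I_2|,\qquad|A'\cap I_1|\le|B'\cap I_1|,\qquad2|A\cap A'|\le2|B\cap B'| .
\]
Add these, and add $|A\cap B'|+|A'\cap B|$ to both sides. The result is $|A|+|A'|\le|B|+|B'|$, which is an equality. So all three are equalities.
\end{proof}

\begin{lem}\label{triple}
Let $g_1g_2g_3=J$ and $E=I_{12}\cup I_{13}\cup I_{23}$. Then $W_E=W_{I_{12}}+W_{I_{13}}+W_{I_{23}}$, and $f_1,f_2,f_3$ are flats. The set $A_0$ supports no point of $\Delta$, and its neighbors lie in $B_0$. The triple is tight if and only if the degrees of the three sectors add up to $2\hat c$.
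\end{lem}

\begin{proof}
For $m\in\Delta$, the numbers $\br{\Theta^k,m}$ are non-negative integers with sum $1-\br{l,m}$. If $m$ is supported where $l_j=0$, two of them vanish, so $m$ is supported in one of $I_{12},I_{13},I_{23}$. If $m=\varepsilon_b+m'$ with $m'$ supported in $A_0$, all three are positive, so $l_b=-2$. This proves all but the last assertion. The sum of the degrees, minus $2\hat c$, equals
\[
\sum_{k=1}^3|\Fix g_k|-2\sum_j(l_j+1)=\sum_{k=1}^3\big(|B_k|-|A_k|\big)+2\big(|B_0|-|A_0|\big),
\]
and every term on the right is non-negative by Lemma \ref{hall}.
\end{proof}

\subsection{The A-model}\label{amodel}

Here $H_I=\sA_I$. Property 1 follows from the symmetry of the tensor product and $\zeta^2=J$. Property 2 holds because all the functors involved commute with external tensor products.

We next prove \eqref{wedge}. A kernel acts on Hochschild homology through the residue pairing with its Chern character \cite{PV0}. By the supertrace formula of the same paper, the Koszul factorization formed from $r$ pairs $(a_i,b_i)$ has Chern character $\pm\prod da_i\wedge db_i$ if there are $2r$ variables, and zero if there are fewer. The kernel of $\lambda_f$ is formed from the pairs $(w_b,x_b)$ and the $|I'|$ pairs which define the diagonal kernel of $W_{I'}$. It lives in $2|I'|+|A|+|B|$ variables. Since the diagonal acts as the identity, we obtain \eqref{wedge} for a tight flat. We also see that $\lambda_f=0$, and so $\rho_f=0$, if $I'$ is good and $|A|<|B|$.

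\begin{lem}\label{koszul}
Let $\alpha_b$, for $b\in B$, be quasi-homogeneous of degree $1-q_b$ on $\C^S\times\C^A$, with no common zero on $0\times(\C^A\setminus0)$. Let $\Kos(\alpha)=(\OO\otimes\bigwedge\C^B,\alpha\wedge)$. Its push-forward to $\C^S$ is a perfect complex. Its class in $K_0(\C^S)=\Z$ is $c(A,B)$ if $|A|=|B|$, and zero otherwise.
\end{lem}

\begin{proof}
The cohomology is finite over $\C^S$ by the graded Nakayama lemma. The class is the Euler characteristic of the fiber over the origin. This is the value at $s=1$ of $(-1)^{|B|}\prod_b(1-s^{1-q_b})/\prod_a(1-s^{q_a})$.
\end{proof}

The map which a kernel induces on Hochschild homology depends only on its class in $K_0$. So we may replace such a push-forward by the corresponding integer.

\begin{proof}[Proof of Property 3]
The functor $i_*p^*$ of the flat $f$ is the tensor product with the Koszul factorization formed from the pairs $(w_b,x_b)$. Restrict it to $x_{B'}=0$. The pairs with $b\in B\setminus B'$ cut out the subspace $x_{B\cup B'}=0$, and the remaining pairs become $\Kos(w_b:b\in B\cap B')$. By Lemmas \ref{hall} and \ref{koszul}, pushing forward along $\C^{A\cap A'}$ replaces this complex by $c(A\cap A',B\cap B')$. The operations that remain are those of $\rho_{f'|I_1}$ followed by $\lambda_{f|I_2}$. Thus
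\[
\rho_{f'}\lambda_f=c(A\cap A',B\cap B')\,\lambda_{f|I_2}\,\rho_{f'|I_1},
\]
and the property follows by adjunction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{formula}]
We start from the construction of \cite[\S\S4--6]{PV}. The curve is $\mathbb P^1$, marked at $0,1,\infty$, with line bundles $\mathscr L_j$ of degree $l_j$. Away from the marked points, $\mathscr L_j$ is generated by
\[
s_j=z^{\Theta^1_j}(1-z)^{\Theta^2_j}\Big(\frac{dz}{z(1-z)}\Big)^{q_j}.
\]
The meaning of this expression is that each $G$-invariant Laurent monomial $s^m$ is a single-valued section of $\omega_{\log}^{\br{q,m}}$. Its leading coefficients at $0,1,\infty$, in the coordinates $z,1-z,1/z$ and relative to the forms of residue one, are $1$, $(-1)^{\br{q,m}}$ and $(-1)^{\br{\Theta^2,m}}$.

The space $H^0(\bigoplus\mathscr L_j)$ is $\C^S$, where $S=\{j:l_j=0\}$, with basis $s_j$. By the preceding paragraph we can choose the rigidification so that the evaluation map $\mathrm{ev}:\C^S\to\prod_k\C^{\Fix g_k}$ sends $x$ to the fixed coordinates of
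\[
(x,\ \zeta x,\ e^{\pi i\Theta^2}x).
\]
Other rigidifications differ by $G^3$, which does not affect invariant insertions. Also $H^1(\bigoplus\mathscr L_j)=\C^{B_0}$.

The fundamental factorization is a Koszul factorization built on a two-term complex which computes $R\Gamma(\bigoplus\mathscr L_j)$. The pairs belonging to the acyclic part of that complex cut out $\C^S$. The correlator is therefore the map on Hochschild homology induced by
\[
\mathcal E\longmapsto\Gamma\big(\C^S,\ \mathrm{ev}^*\mathcal E\otimes\Kos(\alpha)\big),
\]
where $\alpha=(\alpha_b)_{b\in B_0}$ is the Witten map. The component $\alpha_b$ has degree $1-q_b$. The components have no common zero on $\ker(\mathrm{ev})\setminus 0=\C^{A_0}\setminus0$, because the fundamental factorization is supported at the origin.

Push forward along $\C^{A_0}$. Lemma \ref{koszul} gives the factor $c(A_0,B_0)$, or zero if $|A_0|<|B_0|$. What remains is the functor of sections over the image of $\mathrm{ev}$. On this subspace the variables of $B_k$ vanish and those of $A_k$ are free. This produces $\rho_{f_k}$, which is zero unless $f_k$ is tight.

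Finally, the two copies of $\C^{I_{12}}$ are related by $\zeta$, which produces $\eta_{I_{12}}$, and the same holds for $I_{13}$. The copies of $\C^{I_{23}}$ are related by $\zeta^{-1}$. The discrepancy is the automorphism $1\otimes J$ of $\sA_{I_{12}}\otimes\sA_{I_{23}}$. This is the action of $g_1$, so it fixes $\rho_{f_2}a_2$.
\end{proof}

\subsection{Weights in the B-model}\label{weights}

We will not compute with Hochschild cochains. Instead we let the coefficients of $W^T$ vary, so that the torus of $Y$ acts. A class of a suitable weight is then determined by its restriction to an open set that splits as a product. This is so even when $W^T$ has no critical point in that open set.

A \emph{face} is the intersection $\theta$ of $\Delta$ with a face of the cone spanned by $\Delta$. Let $K_\theta$ be the cone spanned by $\theta$; it is subdivided by $\Sigma$. Suppose $\theta$ is supported in $I$. Let $X(\theta,I)$ be the toric stack \cite{BCS} with lattice $\Z^I$, fan $\Sigma|_\theta$, and the vertices of $\Sigma|_\theta$ as ray generators. Its torus $T$ has coordinates $y_j$ for $j\in I$.

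Smaller faces give open substacks, and $X(\emptyset,I)=T$. If a face is a union $\theta\sqcup\theta'$ supported in disjoint sets $I$ and $I'$, its triangulation is a join. So $X(\theta\sqcup\theta',I\sqcup I')=X(\theta,I)\times X(\theta',I')$.

From now on a \emph{weight} is an element of $\Lambda$, restricted to the coordinates in use. On $X=X(\theta,I)$, a weight $n$ defines the equivariant line bundle $L_n=\OO(\sum_v\br{n,v}D_v)$, where $D_v$ is the divisor of the vertex $v$. It has an invariant rational section $y^n$. The canonical bundle is $L_{-q}$.

Introduce variables $u_j$ of cohomological degree $2$, with $u_jy_j$ invariant under $T$. In the category of graded $T$-equivariant factorizations of $\sum u_j(p_1^*y_j-p_2^*y_j)$ on $X\times X\times\operatorname{Spec}\C[u]$, put
\[
R_n(\theta,I)=\Ext^*(\delta_*\OO,\delta_*L_{n-q}),\qquad R_n(I)=R_n(\Delta_I,I).
\]
These spaces carry the following structures.
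\begin{itemize}
\item There is a product $R_n\otimes R_{n'}\to R_{n+n'-q}$, given by $ab=(a\otimes p_1^*L_{n'-q})\circ b$. If $y^{n-q}$ is regular, it is an element of $R_n$.
\item Multiplication by $u^{n-n'}$ maps $R_n$ to $R_{n'}$ whenever $n-n'\in\NN^I$. We omit these powers of $u$ from formulas, since the weights determine them.
\item Restriction to a smaller face is multiplicative, and so are the K\"unneth isomorphisms.
\item An element $g\in G$ acts by tensoring with $p_1^*L_{-\Theta^g}\otimes p_2^*L_{\Theta^g}$. This preserves all the preceding structures and fixes the sections $y^n$.
\end{itemize}
Convolution of kernels is a bifunctor, and convolution with $\delta_*L$ on the two sides is the tensor product with $p_1^*L$ and with $p_2^*L$. It follows that
\begin{equation}\label{braid}
ab=(-1)^{\deg a\deg b}(g\cdot b)\,a\qquad\text{for }a\in R_n\text{ and }g=e^{2\pi i(n-q)} .
\end{equation}

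Let $R_{[n]}$ be the direct limit of the $R_{n'}$ as $n'$ decreases in $n+\Z^I$. Inverting $u$ and taking $T$-invariants amounts to setting $u=1$. So $R_{[n]}$ is the $\Z/2$-graded group $\Ext^*(\delta_*\OO,\delta_*L_{n-q})$ for the potential $F=\sum y_j$.

The map $\pi:Y\to X(\Delta,[N])$ is a Galois cover with group $\widehat G=\Hom(G,\C^*)$, and $\pi_*\OO=\bigoplus_gL_{\Theta^g-q}$. The pull-back of the diagonal under $\pi\times\pi$ is the sum of the graphs $\Gamma_\chi$ of the deck transformations. By adjunction, $\bigoplus_gR_{[\Theta^g]}([N])=\bigoplus_\chi\Ext^*(\OO_{\Gamma_\chi},\delta_*\OO_Y)$. This is the decomposition into characters of $G$, and the inclusion of the summand $\chi=1$ is the algebra map given by push-forward. Hence
\begin{equation}\label{HH}
\HH^*(Y,W^T)=\bigoplus_{g\in G}R_{[\Theta^g]}([N])^G .
\end{equation}
We call the summands the sectors. A class of cohomological degree $d$ in $R_n$ has degree $d+2|n-q|$ in the $\Q$-grading.

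We compute $R_n$ with a truncation of the complex of Borisov and Mavlyutov \cite{BM,Bo}. Let $C_n(\theta,I)$ be spanned by the symbols $x^my^k\omega$, linear in $\omega$, where
\[
m\in K_\theta\cap\Z^I,\qquad k\in(n+\NN^I)\cap K_\theta^\vee,\qquad\br{k,m}=0,\qquad\omega\in\textstyle\bigwedge(\xi_j:j\in I).
\]
Such a symbol has degree $\deg\omega+2|k-n|$. We identify $v\in\Z^I$ with $\sum v_j\xi_j$, and write $\iota_j$ for the contraction dual to $\xi_j$. The differential is
\[
D(x^my^k\omega)=\sum_vc_v\,x^{m+v}y^k\,v\wedge\omega+\sum_{j\in I}x^my^{k+\varepsilon_j}\iota_j\omega .
\]
Here $v$ runs over the vertices which lie in a common cone of $\Sigma|_\theta$ with $m$. Terms which violate the orthogonality condition are zero.

\begin{prop}\label{model}
There are isomorphisms $R_n(\theta,I)\cong H^*(C_n(\theta,I))$ with the following properties. Powers of $u$ act by the inclusions of complexes. Restriction to a face sets $x^m=0$ for $m$ outside its cone. The section $y^{n-q}$ corresponds to the symbol $y^n$. The group $G$ acts on $x^m$ by the character $\pm m$, with a fixed sign.
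\end{prop}

\begin{proof}
\emph{Step 1.} Let $\sigma:IX\to X$ be the inertia stack. There is a quasi-isomorphism
\[
\delta^*\delta_*\OO\longrightarrow\sigma_*\big(\Omega_{IX}^{-\bullet}[u],\ \textstyle\sum u_j\,dy_j\wedge\big).
\]
This is the Hochschild-Kostant-Rosenberg theorem for factorizations (see \cite{LP} and \cite[Theorem 1.1]{CKS}), with parameters $u$. We recall the map, since we need it to be local and equivariant. Resolve $\delta_*\OO$ by the completed bar complex, whose differential includes insertion of the potential. On a chart $[V/H]$, applying $\delta^*$ gives the sum over $h\in H$ of the $h$-twisted Hochschild complexes of $V$. The map sends $a_0\otimes\dots\otimes a_r$ to the restriction of $a_0\,da_1\cdots da_r/r!$ to $V^h$. It is $\C[u]$-linear, commutes with $T$ and with \'etale maps of charts, and turns insertion of the potential into the wedge product with its differential. Modulo $u$ it is the classical quasi-isomorphism for orbifolds. Both sides are $u$-adically complete in each degree, so it is a quasi-isomorphism.

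By adjunction and duality for the finite map $\sigma$, it follows that $R_n$ is the $T$-invariant hypercohomology of $\Omega_{IX}^{-\bullet}[u]\otimes L_n$, with $r$-forms placed in degree $|I|-r$.

\emph{Step 2.} Fix a cone $\tau$ of $\Sigma|_\theta$, and define $C_n(\tau)$ as above with $\tau$ in place of $K_\theta$. On the chart of $\tau$, the coefficient of $u^{k-n}$ in the complex of Step 1 vanishes unless $k\in\tau^\vee$. In that case put $\tau_0=\tau\cap k^\perp$. The coefficient is then
\[
\bigoplus_{m\in\mathrm{Box}(\tau_0)}y^k\textstyle\bigwedge(\tau_0^\perp).
\]
Here $\tau_0^\perp$ lies in the span of the $d\log y_j$, and $\mathrm{Box}(\tau_0)$ is the set of lattice points $\sum s_vv$ of $\tau_0$ with $0\le s_v<1$. These points index components of the inertia stack \cite{BCS}, and $G$ acts on the component $m$ by the character $\pm m$.

Contraction with $\prod d\log y_j$ identifies $\bigwedge(\tau_0^\perp)$ with the space of those $\omega$ that are divisible by all vertices of $\tau_0$. With a suitable sign in each degree, it turns $d\log y_j\wedge$ into $\iota_j$. Sending $\omega$ on the component $m$ to $x^my^k\omega$ defines a chain map to $C_n(\tau)$, compatible with restriction to faces of $\tau$.

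The ring $\C[\tau_0\cap\Z^I]$ is free over $\C[x^v:v\text{ a vertex of }\tau_0]$, with basis $\mathrm{Box}(\tau_0)$. For fixed $k$, the first sum in $D$ is the Koszul differential of this regular sequence. So our map is a quasi-isomorphism on the graded pieces of the filtration by $|k|$. This filtration is finite in each degree, so the map is a quasi-isomorphism.

\emph{Step 3.} It remains to see that the \v Cech complex of the $C_n(\tau)$, for the cover by maximal cones, resolves $C_n(\theta,I)$. Fix $m$ and $k$ with $\br{k,m}=0$, and let $\tau_m$ be the smallest cone containing $m$. If $k\notin\tau_m^\vee$, there are no terms. Otherwise $k\perp\tau_m$. After scaling $k$ to be integral, we obtain the weight $k$ part of the \v Cech complex of $\OO$ on the orbit closure of $\tau_m$. Its fan has convex support, so the higher cohomology vanishes \cite[Theorem 9.2.3]{CLS}. There is a global section exactly when $k\in K_\theta^\vee$.
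\end{proof}

For $\theta=\emptyset$ this gives $R_n(\emptyset,I)=\C\,y^{n-q}$.

\begin{lem}\label{restrict}
If $\theta'\subset\theta$ is a face and $\br{n,m}>0$ for all $m\in\theta\setminus\theta'$, then the restriction $R_n(\theta,I)\to R_n(\theta',I)$ is an isomorphism.
\end{lem}

\begin{proof}
Every $k\in n+\NN^I$ is also positive on $\theta\setminus\theta'$, so $C_n(\theta,I)=C_n(\theta',I)$.
\end{proof}

Suppose that the coordinates of $n$ in $I'\subset I$ are zero, and that $n$ is positive on $\Delta_I\setminus\Delta_{I'}$. The lemma and the K\"unneth formula give an equivariant isomorphism
\[
R_0(I')\xrightarrow{\ \sim\ }R_n(I),\qquad\beta\mapsto\beta[n].
\]
It has the following property. On any face $\theta'\sqcup\theta''$, with $\theta'$ supported in $I'$ and $\theta''$ in $I\setminus I'$,
\begin{equation}\label{lift}
\beta[n]\quad\text{restricts to}\quad\beta|_{\theta'}\otimes y^{n-q}.
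\end{equation}
For $\theta''=\emptyset$ this follows from the definition, and Lemma \ref{restrict} reduces the general case to that one.

The next result is the main use of non-degeneracy on the B-side. Let $n^+$ be obtained from $n$ by replacing each negative coordinate by its fractional part.

\begin{prop}\label{key}
Let $n_j\le1$ for all $j$. Suppose that every set $A\subset\{j:n_j<0\}$ which supports no point of $\theta$ has at least $|A|$ neighbors in $\theta$. Then $R_{n^+}(\theta,I)\to R_n(\theta,I)$ is an isomorphism.
\end{prop}

\begin{proof}
The quotient $C_n/C_{n^+}$ is spanned by the symbols in which $k$ has a negative coordinate. We show that it is acyclic. The differential never lowers a coordinate of $k$, and each degree involves finitely many $k$. So we may filter, and assume that the set of negative coordinates of $k$ and their values are fixed.

Let $-\kappa<0$ be the minimum of $k_j/q_j$, and let $A$ be the set where it is attained. If $A$ supports a point of $\theta$, then $k\notin K_\theta^\vee$ and the piece is zero. Otherwise let $B$ be the set of neighbors of $A$, so that $|B|\ge|A|$.

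For $b\in B$, evaluating $k$ on a point $\varepsilon_b+m'$ shows that $k_b-\kappa(1-q_b)$ is an integer, which must be non-negative. In particular the piece is zero if $B$ contains one of the negative coordinates. Assume it does not. The number $\kappa(1-q_b)$ is positive and congruent to $n_b\le1$ modulo $\Z$, so it is at least $n_b$. Thus the condition $k_b\ge n_b$ excludes nothing further.

Filter again, to fix all coordinates of $k$ outside $B$. Let $k^0$ be the weight with these coordinates and with $k^0_b=\kappa(1-q_b)$ for $b\in B$. The vector $k^0+\kappa q$ vanishes on $A$, equals $\kappa$ on $B$, and is positive elsewhere. For $m\in\theta$ involving $B$ we therefore have
\[
\br{k^0,m}=\br{k^0+\kappa q,m}-\kappa\ge0,
\]
with equality exactly when $m=\varepsilon_b+m'$ for some $b\in B$ and $m'$ supported in $A$.

If $k^0$ is negative on a point of $\theta$ not involving $B$, the piece is zero. Otherwise $\theta'=\theta\cap(k^0)^\perp$ is a face, and $K_{\theta'}^\vee\cap\Z^B=\NN^B$. After division by $y^{k^0}$, the piece is the complex for $\theta'$ with weights in $\Z^B$, in which only $j\in B$ occurs in the second sum of $D$. By Steps 2 and 3 above, it computes a direct summand of the hypercohomology of $(\Omega^\bullet,dF_B\wedge)$ on the inertia stack of $X(\theta',I)$, where $F_B=\sum_{b\in B}y_b$. An invariant function without critical points has none on any fixed locus. So it suffices to show that $F_B$ has no critical point on $X(\theta',I)$.

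Consider the chart of a cone $\tau$. The vertices of $\tau$ which involve $B$ are linearly independent, and lie in the hyperplane $(k^0)^\perp$ of $\Q^{A\cup B}$. Their number is at most $|A|+|B|-1<2|B|$. Each involves exactly one variable of $B$, with exponent one. So some $b\in B$ occurs in at most one vertex. If it occurs in none, then $y_b\,\partial F_B/\partial y_b=y_b$ is invertible on the chart. If it occurs only in $v$, then $\partial F_B/\partial z_v=y_b/z_v$ is invertible.
\end{proof}

By Lemma \ref{hall}(a), the hypothesis on neighbors holds for $\theta=\Delta_I$ with $I$ good. We note one special case. If $\nu\in\{0,1\}^I$ and the hypothesis holds for $n=\nu-q$, then $n^+=\one-q$ is positive on $\theta$. Hence
\begin{equation}\label{line}
R_{\nu-q}(\theta,I)\ \text{ is one-dimensional, with generator }y^{\one-2q}.
\end{equation}

\subsection{Products in the B-model}\label{bmodel}

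For good $I$ put $\sB_I=R_0(I)$. By Proposition \ref{key}, $\sB_I=R_{[0]}(I)$, and $\beta\mapsto\beta[\Theta^g]$ identifies $(\sB_{\Fix g})^G$ with the sector $g$ in \eqref{HH}. Using \eqref{line}, define $\eta_I$ by
\[
\beta\beta'=\eta_I(\beta,\beta')\,y^{\one-2q}\quad\text{in }R_{-q}(I).
\]
For a tight flat $f=(I',A,B)$, let $\lambda_f(\beta)$ be the image of $\beta[\one_B]$ in $R_0(I)$. Property 1 follows from \eqref{braid}, and Property 2 from the K\"unneth formula.

Let $K=K_{\Delta_I}$. Let $\Omega(K)\subset C_0(\Delta_I,I)$ be the span of the symbols $x^m\omega$ in which $\omega$ involves only those $\xi_j$ with $m_j>0$. It is a subcomplex, on which the second sum in $D$ vanishes. For fixed $m$, that sum acts on $C_0$ as the Koszul differential of the variables $y_j$ with $m_j=0$. The differential $D$ preserves $\br{q,m}-\deg\omega-|k|$, and fixing this number and the degree leaves a finite-dimensional space. Filtering by $\br{q,m}$, we conclude that
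\begin{equation}\label{omegaK}
\sB_I=H^*(\Omega(K)).
\end{equation}

\begin{lem}\label{duality}
The space $\sB_I$ is finite-dimensional and concentrated in degree $|I|$, and $\eta_I$ is non-degenerate.
\end{lem}

\begin{proof}
Let $X=X(\Delta_I,I)$. By Proposition \ref{key} and Lemma \ref{restrict}, $R_{[q]}(I)=\C\cdot1$. So every regular function on $X$ acts on $\delta_*\OO$ as a constant, and is therefore constant on $\mathrm{Crit}(F)$. The fan has convex support, so $X$ is proper over $\operatorname{Spec}\Gamma(\OO_X)$. Hence $\mathrm{Crit}(F)$ is proper.

We now use Serre duality for factorizations with proper critical locus \cite{Pr,LP,FK}. It says that the groups $\Ext^*$ are finite-dimensional, and that the Serre functor is the tensor product with the canonical bundle, shifted by the dimension. On $X\times X$ it shows that composition
\[
\Ext^*(\delta_*L_{-q},\delta_*L_{-2q})\otimes\Ext^*(\delta_*\OO,\delta_*L_{-q})\to\Ext^*(\delta_*\OO,\delta_*L_{-2q}),
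\]
followed by a linear functional, is a perfect pairing. The target is the line $R_{[-q]}(I)=R_{-q}(I)$, so $\eta_I$ is non-degenerate.

This line lies in degree $2|I|$, while $\sB_I$ lies in degrees at most $|I|$ by \eqref{omegaK}. So $\sB_I$ lies in degree $|I|$.
\end{proof}

In particular the sector $g$ has degree $\deg_W$. The constants $c(A,B)$ arise on this side as ratios of Gamma values.

\begin{lem}\label{gamma}
Let $I$ be good, and let $\nu=\one-\one_A+\one_B$ for disjoint $A,B\subset I$ of equal size. If $\br{\nu,m}\ge2$ on $\Delta_I$, then
\[
y^{\nu-2q}=c(A,B)\,y^{\one-2q}\quad\text{in }R_{-q}(I).
\]
\end{lem}

\begin{proof}
By \eqref{line}, $y^{\nu-q}-\kappa y^{\one-q}=D\gamma_1$ in $C_{-q}$, for some $\kappa\in\C$ and $\gamma_1$ of degree $2|I|-1$. Put
\[
\partial(x^my^k\omega)=x^my^k\sum_jk_j\iota_j\omega .
\]
This operator has degree $-1$, squares to zero, and anticommutes with $D$. The cohomology of $C_{-q}$ lies only in degree $2|I|$. So we can solve $D\gamma_{i+1}=-\partial\gamma_i$ successively, and the process stops because degrees are non-negative. Thus $y^{\nu-q}-\kappa y^{\one-q}$ lies in the image of $D+\partial$.

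Define a functional on $C_{-q}$ by $y^k\mapsto\prod_j(-1)^{k_j+q_j}\Gamma(k_j)$, and by zero on the symbols with $m\ne0$ or $\deg\omega>0$. We have
\[
(D+\partial)(y^k\xi_j)=y^{k+\varepsilon_j}+k_jy^k+(\text{terms with }m\ne0).
\]
Since $\Gamma(s+1)=s\Gamma(s)$, the functional kills the image of $D+\partial$. It follows that $\kappa=\prod_Aq_a^{-1}\prod_B(q_b-1)=c(A,B)$.
\end{proof}

To define $\rho_f$, consider any partition $f=(I',A,B)$ of a set $E$ such that $\Delta_{I'\cup A}=\Delta_{I'}$. Let $\theta_f$ be the set of points $\varepsilon_b+m'$ of $\Delta$ with $b\in B$ and $m'$ supported in $A$. The functional
\[
m\longmapsto\sum_{b\in B}m_b-\sum_{j\in A\cup B}q_jm_j
\]
is non-negative on $\Delta_E$, and vanishes exactly on $\Delta_{I'}\sqcup\theta_f$. So this union is a face.

If $f$ is a tight flat of a good set $I$, then \eqref{line} applies to $R_{\one_B-q}(\theta_f,A\cup B)$ by Lemma \ref{hall}(a). Define $\ell:R_0(\theta_f,A\cup B)\to\C$ by
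\[
\gamma\cdot y^{\one_B-q}=\ell(\gamma)\,y^{\one-2q}.
\]
This functional is even and $G$-invariant, so by \eqref{braid} the order of the factors does not matter. Let $\rho_f:\sB_I\to\sB_{I'}$ be the restriction to the face $\Delta_{I'}\sqcup\theta_f$, followed by $1\otimes\ell$.

\begin{proof}[Proof of Property 3]
Put $I_0=I_1\cap I_2$, $E=I_1\cup I_2$ and $\nu=\one_B+\one_{B'}$. We must compute $\beta[\one_B]\cdot\beta'[\one_{B'}]\in R_{\nu-q}(I)$.

A point of $\Delta_I$ which does not involve $B$ lies in $\Delta_{I_1}$, and one which does not involve $B'$ lies in $\Delta_{I_2}$. So we may apply the preceding construction to the partition of $E$ into $I_0$, $(A\cup A')\cap E$ and $(B\cup B')\cap E$. For the same reason, the resulting face is
\[
\theta=\Delta_{I_0}\sqcup\theta_{f'|I_1}\sqcup\theta_{f|I_2},
\]
whose three parts are supported in $I_0$, $I_1\setminus I_0$ and $I_2\setminus I_0$.

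We claim that $R_{\nu-q}(I)\to R_{\nu-q}(\theta,I)$ is an isomorphism. We have $\br{\nu,m}\ge2$ on $\Delta_I\setminus\Delta_E$. So Lemma \ref{restrict} and the K\"unneth formula reduce us to the map $R_{\nu-q}(\Delta_E,E)\to R_{\nu-q}(\theta,E)$. On $E$ the vector $\nu$ takes the values $0$ and $1$, with zero set $I_0\cup(A'\cap I_1)\cup(A\cap I_2)$. Take a subset of this zero set which supports no point of $\theta$. By Lemma \ref{hall}(a), each of its three parts has at least as many neighbors in $\theta$ as elements. These neighbors can be chosen in the disjoint sets $I_0$, $B'\cap I_1$ and $B\cap I_2$ respectively. So \eqref{line} applies to $\theta$, and then also to $\Delta_E$. This proves the claim.

We may therefore compute on $X(\theta,I)$, which is a product. By \eqref{lift} and the definition of $\rho$,
\[
\beta[\one_B]\cdot\beta'[\one_{B'}]=\eta_{I_0}(\rho_{f'|I_1}\beta,\rho_{f|I_2}\beta')\;y^{\nu'-2q},\qquad\nu'=\one-\one_{A\cap A'}+\one_{B\cap B'} .
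\]
Here $y^{\nu'-2q}$ is regular on $X(\Delta_I,I)$, because $\nu'\ge\nu$ and $\nu'=\one$ on $E$. Lemma \ref{gamma} finishes the proof.
\end{proof}

\begin{proof}[Proof of Property 4]
The correlator is the coefficient of $y^{\one-2q}$ in $a_1a_2a_3$. It vanishes unless $g_1g_2g_3=J$ and the degrees add up to $2\hat c$. By Lemma \ref{triple} we may assume that the triple is tight. Let $I_k'$ be the first part of the flat $f_k$.

Suppose first that $a_k=\lambda_{f_k}\beta_k$ for all $k$. Then $a_k$ is the image of $\beta_k[n_k]$, where $n_k=\Theta^k+\one_{B_k}$. Put
\[
E=I_{12}\cup I_{13}\cup I_{23},\qquad A=\bigcup_{k=0}^3A_k,\qquad B=\bigcup_{k=0}^3B_k,\qquad\nu=n_1+n_2+n_3-q .
\]
Then $\nu+\one_E=\one-\one_A+\one_B$, and the product of the $\beta_k[n_k]$ lies in $R_{\nu-q}([N])$. A point $m\in\Delta\setminus\Delta_E$ has $\br{n_k,m}\ge1$ for each $k$, so $\br{\nu,m}\ge2$. By Lemma \ref{restrict} we may compute on $X(\Delta_E,[N])$. This is the product of a torus and the stacks belonging to $I_{12}$, $I_{13}$ and $I_{23}$. By \eqref{lift} and Lemma \ref{gamma},
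\[
a_1a_2a_3=\con(\beta_1\otimes\beta_2\otimes\beta_3)\,y^{\nu+\one_E-2q}=c(A,B)\,\con(\beta_1\otimes\beta_2\otimes\beta_3)\,y^{\one-2q}.
\]
Since $\rho_{f_k}a_k=c(A_k,B_k)\beta_k$, this is \eqref{corr}. For the triple $(g,g^{-1},J)$ all three flats are trivial. So we have also shown that the sectors $g$ and $g^{-1}$ are paired by $\eta_{\Fix g}$.

By \eqref{split} and supercommutativity, it remains to show that the correlator vanishes if $\rho_{f_1}a_1=0$. The product $a_2a_3$ comes from $R_n$ with $n=\Theta^2+\Theta^3-q=-\Theta^1-l$. Hence it also comes from $R_{n-\one_{B_0}}$. The coordinates of this last weight are at most $1$, and
\[
(n-\one_{B_0})^+=\Theta^{g_1^{-1}}+\one_{B_1}.
\]
By Proposition \ref{key}, $a_2a_3$ is the image of $\beta[\Theta^{g_1^{-1}}+\one_{B_1}]$ for some $\beta\in\sB_{I_1'}$. That is, it equals $\lambda_{f_1}\beta$ in the sector $g_1^{-1}$. The correlator is therefore $\eta(a_1,\lambda_{f_1}\beta)=\eta(\rho_{f_1}a_1,\beta)=0$.
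\end{proof}

\subsection{Comparison of the state spaces}\label{states}

Let $\sA_I^{\mathrm{fl}}\subset\sA_I$ and $\sB_I^{\mathrm{fl}}\subset\sB_I$ be the sums of the images of $\lambda_f$ over the non-trivial tight flats. These sums need not be direct. For example, $x_1x_2x_3+x_4(x_1^2+x_2^2+x_3^2+x_4^2)$ has three such flats, and their classes add up to zero. We must show that the same relations hold on both sides.

\begin{lem}\label{hodge}
The pairing $\eta_I$ is non-degenerate on $\sA_I^{\mathrm{fl}}$. The forms \eqref{wedge}, for all non-trivial tight flats, span a subspace of dimension $\dim\sA_I^{\mathrm{fl}}$ in
\[
V_I=H^{|I|}(\Omega^\bullet(\C^I),d+dW_I\wedge).
\]
\end{lem}

\begin{proof}
Integration of $e^{W_I}\omega$ identifies $V_I$ with $H^{|I|}(\C^I,\{\operatorname{Re}W_I\ll0\};\C)$, which is the reduced cohomology of the Milnor fiber. Filtering by weighted degree gives $\operatorname{gr}V_I=\sA_I$. We use two classical facts. First, the $J$-invariant part of $V_I$ and its complement are polarized pure Hodge structures, of weights $|I|$ and $|I|-1$, in which $F^r$ is spanned by the forms of weighted degree at most $|I|-r$ \cite{St}. Second, the polarization induces the residue pairing on $\operatorname{gr}V_I$, up to a non-zero constant in each degree (\cite{Va}, \cite[Chapter 10]{He}; compare \cite[Proposition 2.1]{CIR}).

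Formula \eqref{wedge} defines a map $V_{I'}\to V_I$. It is the Thom-Sebastiani product with the generator for the quadric $\sum x_bw_b$ on $\C^{2|B|}$, followed by pull-back along $x\mapsto(x_{I'},x_B,w(x))$. So it is a scalar multiple of a real map. It commutes with $J$ and raises weighted degrees by $|B|$. Hence, up to a scalar, it is a morphism of Hodge structures of type $(|B|,|B|)$.

The sum of the images is thus a sub-Hodge structure. Morphisms of Hodge structures are strict, so its associated graded space is $\sA_I^{\mathrm{fl}}$. A polarization is non-degenerate on a sub-Hodge structure, and the lemma follows.
\end{proof}

Choose integer heights $h_m$ which induce the triangulation $\Sigma$, and put $W_t=\sum c_mt^{h_m}x^m$. Since $W_1=W$, every set that is good for $W$ is good for $W_t$, with finitely many exceptions $t$. The B-model does not depend on the coefficients of $W$.

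\begin{prop}\label{degenerate}
For good $I$, the $G$-modules $\sA_I$ and $\sB_I$ are isomorphic. For all but countably many $t$,
\[
\dim\sB_I^{\mathrm{fl}}\le\dim\sA_I^{\mathrm{fl}}(W_t).
\]
\end{prop}

\begin{proof}
\emph{Step 1.} Put $\xi_j=d\log x_j$. Then $\Omega(K)$ becomes the space of polynomial forms on $\C^I$ whose torus weights lie in $K$. Let $h$ be the strictly convex piecewise linear function defined by the heights, scaled to be integral on lattice points. In the basis $t^{h(m)}x^m$, multiplication by $t^{h_v}x^v$ has the coefficient $t^{h_v+h(m)-h(m+v)}$. The exponent is non-negative. It vanishes exactly when $v$ is a vertex lying in a common cone with $m$. So $dW_t\wedge$ extends to $t=0$, where it equals $D$.

This family is a direct sum of finite-dimensional complexes, indexed by $\br{q,m}-\deg\omega$ and the character of $G$. At $t=0$ it is exact below the top degree, by \eqref{omegaK} and Lemma \ref{duality}. So the same holds for all but countably many $t$, and the top cohomology has constant dimension in each summand. For such $t\neq0$, filtering by $\br{q,m}-\deg\omega$ shows that
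\begin{equation}\label{gr}
\operatorname{gr}H^{|I|}(\Omega(K),d+dW_t\wedge)=H^{|I|}(\Omega(K),dW_t\wedge).
\end{equation}

\emph{Step 2.} We claim that $\Omega(K)\subset\Omega^\bullet(\C^I)$ is a quasi-isomorphism for $d+dW_t\wedge$. For $m\in\NN^I\setminus K$, let $m+n(m)$ be the point of $K$ nearest to $m$. Then $n=n(m)$ lies in $K^\vee$, and $\br{n,m}=-\|n\|^2$. For $v\in\Delta_I$ we have $\|n(m+v)\|\le\|n\|$. Equality holds exactly when $\br{n,v}=0$, and then $n(m+v)=n$.

The numbers $\|n(m)\|^2$ are rational with bounded denominators, so we may filter the quotient complex by them. The graded complex splits according to the vector $n$. On the part belonging to $n$, only the monomials of $W_t$ orthogonal to $n$ contribute. There the anticommutator of the differential with contraction by $\sum n_jx_j\partial_j$ is the non-zero scalar $-\|n\|^2$. This proves the claim.

By \eqref{gr} and the claim, $\sB_I$ is isomorphic as a $G$-module to $\sA_I(W_t)$ or to its dual. The character of $\sA_I(W_t)$ is an Euler characteristic of the Koszul complex, so it does not depend on $t$. It is self-dual because of $\eta_I$. This proves the first assertion.

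\emph{Step 3.} Let $f=(I',A,B)$ be tight, with $B=\{b_1,\dots,b_r\}$. By Lemmas \ref{restrict} and \ref{duality}, the image of $\lambda_f$ in $\sB_I$ is spanned by the classes $y^{\one_B}\beta_0$, where $\beta_0$ is a monomial form of degree $|I'|$ in $\Omega(K_{\Delta_{I'}})$. Let $W^{(i)}$ be the sum of those terms of $(W_t)_I$ which involve $b_i$ but none of $b_{i+1},\dots,b_r$. In the family of Step 1, define
\[
\beta_i=\xi_{b_i}\wedge dW^{(i)}\wedge\beta_{i-1}\in\Omega(K).
\]
For $t\ne0$, the form $\beta_r$ is of the type \eqref{wedge}, with $x_{b_i}w_{b_i}=W^{(i)}$.

The forms $d(W_t)_{I'},dW^{(1)},\dots,dW^{(i-1)}$ annihilate $\beta_{i-1}$. At $t=0$ we therefore have, in $C_0$,
\[
D\big(y_{b_{i+1}}\cdots y_{b_r}\,\xi_{b_i}\wedge\beta_{i-1}\big)=y_{b_i}\cdots y_{b_r}\,\beta_{i-1}-y_{b_{i+1}}\cdots y_{b_r}\,\beta_i .
\]
So $\beta_r$ is cohomologous to $y^{\one_B}\beta_0$. Hence at $t=0$ the forms $\beta_r$, for all non-trivial $f$ and all $\beta_0$, span $\sB_I^{\mathrm{fl}}$.

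The top cohomology has constant dimension, so their span for general $t$ is at least as large. They are homogeneous, so by \eqref{gr} and Step 2 their span in $V_I(W_t)$ is at least as large again. Lemma \ref{hodge} now gives the inequality.
\end{proof}

\subsection{The mirror isomorphism}\label{iso}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a general $t$ as in Proposition \ref{degenerate}. For each set $I$ that is good for $W$, we construct an equivariant isometry $\varphi_I:\sA_I\to\sB_I$ which commutes with the maps $\lambda_f$ and the K\"unneth isomorphisms. By adjunction it will also commute with the $\rho_f$. We use induction on $|I|$, treating $W$ and $W_t$ at the same time. Let $\varphi_\emptyset$ be the identity.

If $W_I$ is a sum of two or more indecomposable polynomials in disjoint variables, let $\varphi_I$ be the tensor product of the maps for the summands. By Lemma \ref{hall}(b), a tight flat of $I$ restricts to a tight flat of each summand. So Property 2 shows that $\varphi_I$ has the required properties.

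Now let $W_I$ be indecomposable. Let $P=\bigoplus_f\sA_{I'}$, where $f=(I',A,B)$ runs over the non-trivial tight flats of $I$. There are surjections
\[
\lambda^{\sA}=\sum_f\lambda_f:P\to\sA_I^{\mathrm{fl}},\qquad\lambda^{\sB}=\sum_f\lambda_f\varphi_{I'}:P\to\sB_I^{\mathrm{fl}} .
\]
By Property 3 and the inductive hypothesis, the two pairings pull back to the same form on $P$. Let $r$ be its rank. It can be computed from the B-model alone, so it is the same for $W$ and $W_t$.

By Lemma \ref{hodge}, the kernel of $\lambda^{\sA}$ is the radical of this form, and $\dim\sA_I^{\mathrm{fl}}=r$ for both polynomials. The kernel of $\lambda^{\sB}$ is contained in the radical, while Proposition \ref{degenerate} gives $\dim\sB_I^{\mathrm{fl}}\le r$. So the two kernels are equal. We obtain an equivariant isometry $\sA_I^{\mathrm{fl}}\to\sB_I^{\mathrm{fl}}$ of non-degenerate subspaces which commutes with every $\lambda_f$.

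The orthogonal complements are isomorphic $G$-modules, by Proposition \ref{degenerate}. A non-degenerate invariant pairing with Property 1 is determined up to isometry by the module. Indeed, for a character $\chi\ne\chi^{-1}$ it amounts to a duality between the $\chi$ and $\chi^{-1}$ components. For $\chi=\chi^{-1}$ it is symmetric or alternating, according to the sign $(-1)^{|I|}\chi(J)$. So we can extend the isometry to $\sA_I$, and the induction is complete.

Finally, let $\varphi:\sH_{W,G}\to\HH^*(Y,W^T)$ be given on the sector $g$ by $a\mapsto(\varphi_{\Fix g}a)[\Theta^g]$. It is a linear isomorphism which preserves degree and parity. It sends $e_g$ to $y^{\Theta^g-q}$ for narrow $g$, and in particular it preserves the unit. By Property 4 it preserves all three-point correlators. Hence it preserves the pairing and the product.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} A. Basalaev, \emph{Landau-Ginzburg mirror symmetry for ADE singularities}, arXiv:2609.33442.

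\bibitem{BT} A. Basalaev and A. Takahashi, \emph{Hochschild cohomology and orbifold Jacobian algebras associated to invertible polynomials}, arXiv:1802.03912.

\bibitem{BHe} P. Berglund and M. Henningson, \emph{Landau-Ginzburg orbifolds, mirror symmetry and the elliptic genus}, Nuclear Phys. B 433 (1995).

\bibitem{BH} P. Berglund and T. H\"ubsch, \emph{A generalized construction of mirror manifolds}, Nuclear Phys. B 393 (1993).

\bibitem{Bo} L. Borisov, \emph{Berglund-H\"ubsch mirror symmetry via vertex algebras}, Comm. Math. Phys. 320 (2013).

\bibitem{BCS} L. Borisov, L. Chen and G. Smith, \emph{The orbifold Chow ring of toric Deligne-Mumford stacks}, J. Amer. Math. Soc. 18 (2005).

\bibitem{BM} L. Borisov and A. Mavlyutov, \emph{String cohomology of Calabi-Yau hypersurfaces via mirror symmetry}, Adv. Math. 180 (2003).

\bibitem{CIR} A. Chiodo, H. Iritani and Y. Ruan, \emph{Landau-Ginzburg/Calabi-Yau correspondence, global mirror symmetry and Orlov equivalence}, Publ. Math. IH\'ES 119 (2014).

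\bibitem{CKS} D. Choa, B. Kim and B. Sreedhar, \emph{Riemann-Roch for stacky matrix factorizations}, arXiv:2202.04418.

\bibitem{Cl} P. Clarke, \emph{Duality for toric Landau-Ginzburg models}, arXiv:0803.0447.

\bibitem{Co} N. Cordner, \emph{Transposing noninvertible polynomials}, arXiv:1503.03103.

\bibitem{CLS} D. Cox, J. Little and H. Schenck, \emph{Toric Varieties}, Amer. Math. Soc., 2011.

\bibitem{FJR} H. Fan, T. Jarvis and Y. Ruan, \emph{The Witten equation, mirror symmetry, and quantum singularity theory}, Ann. of Math. 178 (2013).

\bibitem{FK} D. Favero and T. Kelly, \emph{Fractional Calabi-Yau categories from Landau-Ginzburg models}, arXiv:1610.04918.

\bibitem{FJJS} A. Francis, T. Jarvis, D. Johnson and R. Suggs, \emph{Landau-Ginzburg mirror symmetry for orbifolded Frobenius algebras}, arXiv:1111.2508.

\bibitem{HaL} A. Harder and S. Lee, \emph{Irregular Hodge numbers of stacky Clarke mirror pairs}, arXiv:2408.09016.

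\bibitem{HeL} W. He and S. Li, \emph{Orbifold Landau-Ginzburg mirror symmetry for $x^p+y^q$}, arXiv:2612.49694.

\bibitem{HLSW} W. He, S. Li, Y. Shen and R. Webb, \emph{Landau-Ginzburg mirror symmetry conjecture}, J. Eur. Math. Soc. 24 (2022).

\bibitem{HPSV} W. He, A. Polishchuk, Y. Shen and A. Vaintrob, \emph{A Landau-Ginzburg mirror theorem via matrix factorizations}, arXiv:2001.00536.

\bibitem{He} C. Hertling, \emph{Frobenius Manifolds and Moduli Spaces for Singularities}, Cambridge Univ. Press, 2002.

\bibitem{Kr} M. Krawitz, \emph{FJRW rings and Landau-Ginzburg mirror symmetry}, arXiv:0906.0796.

\bibitem{KPABR} M. Krawitz, N. Priddis, P. Acosta, N. Bergin and H. Rathnakumara, \emph{FJRW-rings and mirror symmetry}, Comm. Math. Phys. 296 (2010).

\bibitem{LP} K. Lin and D. Pomerleano, \emph{Global matrix factorizations}, arXiv:1101.5847.

\bibitem{PV0} A. Polishchuk and A. Vaintrob, \emph{Chern characters and Hirzebruch-Riemann-Roch formula for matrix factorizations}, Duke Math. J. 161 (2012).

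\bibitem{PV} A. Polishchuk and A. Vaintrob, \emph{Matrix factorizations and cohomological field theories}, J. Reine Angew. Math. 714 (2016).

\bibitem{Pr} A. Preygel, \emph{Thom-Sebastiani and duality for matrix factorizations}, arXiv:1101.5834.

\bibitem{Sh} D. Shklyarov, \emph{On Hochschild invariants of Landau-Ginzburg orbifolds}, arXiv:1708.06030.

\bibitem{St} J. Steenbrink, \emph{Intersection form for quasi-homogeneous singularities}, Compositio Math. 34 (1977).

\bibitem{Va} A. Varchenko, \emph{On the local residue and the intersection form on the vanishing cohomology}, Math. USSR-Izv. 26 (1986).

\end{thebibliography}

\end{document}
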